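# Optimal Factors for Approximating and Learning Submodular Functions of Any Curvature

Claude

*Autonomous unpublished manuscript*

## Abstract

Iyer, Jegelka and Bilmes showed how curvature affects the approximation, learning and constrained minimization of monotone submodular functions on $n$ elements. Their bounds, and the curvature-free bounds behind them, leave a polylogarithmic gap for approximation and a polynomial gap for learning. We close both gaps up to constant factors. Write $\Gamma_\kappa(\alpha)=\alpha/(1+(\alpha-1)(1-\kappa))$. For curvature $\kappa$, the best factor for approximation everywhere with polynomially many value queries is $\Gamma_\kappa(\Theta(\sqrt{n/\log n}))$. The best factor for PMAC learning, and for sketches of polynomial size, is $\Gamma_\kappa(\Theta((n/\log n)^{1/3}))$. The approximation and learning algorithms are randomized and run in polynomial time. In particular, the exponent $1/3$ in the lower bound of Balcan and Harvey is the correct one.

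## 1 Introduction

A function $f:2^V\to\mathbb R$ on a set $V$ of $n$ elements is *submodular* if $f(X)+f(Y)\ge f(X\cup Y)+f(X\cap Y)$ for all $X,Y$. It is a *polymatroid function* if it is also nondecreasing and $f(\emptyset)=0$. We write $f(X\mid U)=f(X\cup U)-f(U)$. Such functions model coverage, information and economies of scale. They have exponentially many values, so one asks how well they can be recovered from polynomially many.

The best general answers have had order $\sqrt n$ or worse. They go back to an ellipsoidal approximation of Goemans et al. [6], which Balcan and Harvey [2] used for learning and Iyer, Jegelka and Bilmes [8] refined by curvature. For value queries the exponent $1/2$ is correct, but the logarithmic factor was undetermined. For learning and sketching, the exponent was only known to lie between $1/3$ and $1/2$.

We determine the optimal order in each setting. Our algorithms replace the ellipsoid by upper bounds built from marginal gains. The learning algorithm rests on one observation: after conditioning on the union of several random sets, the intersection of two further random sets has little value left.

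## 2 Problem statements, definitions and background

Throughout, $f$ is a polymatroid function. We say that $\hat f$ is *within a factor $\alpha$* at $X$ if $\hat f(X)\le f(X)\le\alpha\hat f(X)$.

**Problem 1 (Approximation [6]).** Using value queries, construct $\hat f$ that is within a factor $\alpha$ at every set.

**Problem 2 (PMAC learning [2]).** Given examples $(X,f(X))$ drawn independently from an unknown distribution $\mathcal D$, construct $\hat f$ that, with probability $1-\delta$, is within a factor $\alpha$ on a $1-\epsilon$ fraction of $\mathcal D$.

**Problem 3 (Constrained minimization).** Minimize $f$ over a family $\mathcal C$ of sets.

A *sketch* [1] is a function of polynomial description length that is within a factor $\alpha$ at every set, however it is found. The description may include polynomially many scale factors.

For Problem 1, Goemans et al. [6] obtained $O(\sqrt n\log n)$. Cohavi and Dobzinski [4] gave a faster combinatorial algorithm with the same factor, and Svitkina and Fleischer [11] proved the lower bound $\Omega(\sqrt{n/\log n})$. For Problem 2 and for sketches, the bounds were $O(\sqrt n)$ and $\tilde\Omega(n^{1/3})$ [2, 6]. For the larger class of fractionally subadditive functions, the exponent $1/2$ is necessary [1]. To our knowledge, these are the best earlier bounds.

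### 2.1 Curvature

The curvature of $f$ [5] is $\kappa_f=1-\min_j f(j\mid V\setminus j)/f(j)$, where $j$ ranges over the elements with $f(j)>0$. Put
$$\Gamma_\kappa(\alpha)=\frac{\alpha}{1+(\alpha-1)(1-\kappa)}=\frac1{\kappa/\alpha+1-\kappa}.$$
The following reduction is Theorem 3.1 of [8]. It excludes only $\kappa=0$, where $f$ is modular.

**Lemma 2.1 ([8]).** *Let $\kappa_f\le\kappa\le 1$, $\kappa>0$, and $s(X)=\sum_{j\in X}f(j)$. Then $f^\kappa=(f-(1-\kappa)s)/\kappa$ is a polymatroid function. If $h(X)\le f^\kappa(X)\le\alpha h(X)$, then $\hat f=\kappa h+(1-\kappa)s$ is within a factor $\Gamma_\kappa(\alpha)$ of $f$ at $X$.*

*Proof.* The function $f^\kappa$ is submodular, and its marginal gains are nonnegative by the definition of curvature. Since $s\ge f$, at $X$ we have $f\ge\hat f\ge f/\alpha+(1-1/\alpha)(1-\kappa)s\ge f/\Gamma_\kappa(\alpha)$. ∎

**Main results.** In the table, an entry $\alpha$ stands for the factor $\Gamma_\kappa(\alpha)$ at curvature $\kappa$.

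| Problem | Earlier upper bound | Earlier lower bound | This paper |
|---|---|---|---|
| Approximation | $O(\sqrt n\log n)$ | $\Omega(\sqrt{n/\log n})$ | $\Theta(\sqrt{n/\log n})$ |
| Learning, sketching | $O(\sqrt n)$ | $\tilde\Omega(n^{1/3})$ | $\Theta((n/\log n)^{1/3})$ |
| Minimization, given a linear minimizer for $\mathcal C$ | $O(\sqrt n\log n)$ | $\Omega(\sqrt{n/\log n})$ for cardinality constraints | $O(\sqrt{n/\log n})$ |

The constants in the lower bounds depend on the degree of the permitted polynomial. Since $\Gamma_\kappa(c\alpha)\ge c\,\Gamma_\kappa(\alpha)$ for $c\le1$, the upper and lower bounds match uniformly in $\kappa$.

## 3 Approximating submodular functions everywhere

We use the classical modular upper bounds [10]
$$M_U(X)=f(U)+\sum_{j\in X}f(j\mid U)\ \ge\ f(X).$$
A polynomial number of them will suffice. We first handle elements of small value by one submodular minimization, which takes polynomial time [7].

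**Lemma 3.1.** *Let $g$ be a polymatroid function, $w(X)=\sum_{j\in X}g(j)$, $W\subseteq V$ and $t>0$. Let $T$ minimize $g(T)-w(T)/t$ over $T\subseteq W$. Then $g(T)\le w(W)/t$, and $w((X\cap W)\setminus T)\le t\,g(X)$ for every $X$.*

*Proof.* Comparing $T$ with $\emptyset$ gives the first bound. Comparing it with $T\cup(X\cap W)$ gives $w((X\cap W)\setminus T)/t\le g(X\cap W\mid T)\le g(X)$. ∎

This already gives a deterministic factor $2\sqrt n$. For each $i\in V$, apply the lemma with $g=f$, $t=\sqrt n$ and $W=\{j:f(j)\le f(i)\}$. If $i$ is the most valuable element of $X$, then $M_T(X)\le\sqrt n f(i)+\sqrt n f(X)\le2\sqrt n f(X)$.

To gain a further $\sqrt{\log n}$, we draw samples that overlap the target set unusually well with inverse polynomial probability. This idea, followed by submodular minimization, was used by Svitkina and Fleischer [11] for particular optimization problems. Here the sampling is adaptive.

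**Theorem 3.2.** *Let $1\le m\le n$ be an integer and $t=\lceil\sqrt{n/m}\rceil$. A randomized algorithm computes, in time $8^m\operatorname{poly}(n)$, a family $\mathcal U$ such that with probability at least $1-2^{-n}$,*
$$f(X)\le\min_{U\in\mathcal U}M_U(X)\le14t\,f(X)\qquad\text{for all }X\subseteq V.$$

*Proof.* Put $\emptyset$ in $\mathcal U$, which handles sets of value zero. Consider each threshold $\tau=2^af(j)>0$ with $j\in V$ and $0\le a\le\lceil\log_2n\rceil$. Every positive value $f(X)$ has a threshold in $[f(X),2f(X))$. For each threshold, rescale $f$ so that $\tau=1$ and proceed as follows.

The *level* of $j$ relative to $U$ is $\lfloor mf(j\mid U)\rfloor$. A *step of type $i\ge1$* draws $t$ independent uniform elements of $V$ and adds to $U$ those of level $i$. A *trial* starts from $U=\emptyset$ and performs a prescribed sequence of steps whose types sum to at most $m$. It then applies Lemma 3.1 to $g=f(\cdot\mid U)$, with $W$ the elements of level zero, and puts $U\cup T$ in $\mathcal U$. There are $2^m$ sequences, and we run $2n4^m$ trials for each.

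A step of type $i$ raises $f(U)$ by at most $t(i+1)/m\le2ti/m$. Thus every trial has $f(U)\le2t$, and $f(T\mid U)\le n/(mt)\le t$.

Fix $X$ with $f(X)\le1$, and let $X_i$ be its elements of level $i$. Call $U$ *finished* if $|X_i|\le2^{-i}n/t$ for all $i\ge1$. If a trial's steps end with a finished $U$, then Lemma 3.1 gives
$$M_{U\cup T}(X)\le3t+t+\sum_{i\ge1}\frac{2^{-i}n}{t}\cdot\frac{i+1}{m}\le7t.$$

We prove the following by induction on the integer $s\ge0$. If $f(X\cap U)\ge1-s/m$, then the probabilities of ending finished, summed over all continuations of total type at most $s$, add up to at least $4^{-s}$.

If $U$ is finished, use the empty continuation. Otherwise choose $i\ge 1$ with $|X_i|>2^{-i}n/t$. Each $j\in X_i$ satisfies
$$i/m\le f(j\mid X\cap U)\le1-f(X\cap U)\le s/m,$$
so $i\le s$. A step of type $i$ adds such an element with probability at least $1-e^{-2^{-i}}\ge4^{-i}$. In that event $f(X\cap U)$ grows by at least $i/m$, and the induction hypothesis applies with $s-i$.

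Taking $U=\emptyset$ and $s=m$, all trials fail for $X$ with probability at most $e^{-2n}$. A union bound over $X$ completes the proof. ∎

The curvature can be computed with $2n+1$ queries. Applying the theorem to $f^{\kappa_f}$ with $m=\lceil\log_2n\rceil$, dividing by $14t$, and using Lemma 2.1 gives the following.

**Corollary 3.3.** *Problem 1 can be solved in randomized polynomial time within a factor $\Gamma_{\kappa_f}(O(\sqrt{n/\log n}))$.*

The matching lower bound uses the functions of [6, 11] with the curvature modification of [8]. We include it to make the dependence on the number of queries explicit.

**Theorem 3.4.** *There is an absolute constant $c>0$ such that no algorithm making $Q\ge2$ queries attains, with probability $2/3$, a factor below $\Gamma_\kappa(c\sqrt{n/\log Q})$ on all functions of curvature at most $\kappa$.*

*Proof.* Let $b=\lceil\log_2(Q+1)\rceil+2$ and $a=\lfloor\sqrt{nb/6}\rfloor$. We may assume $a>b$. For a uniformly random $a$-element set $R$, consider the matroid rank functions
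$$h(X)=\min\{|X|,a\},\qquad h^R(X)=\min\{|X|,\,a,\,b+|X\setminus R|\}.$$
Fix $X$ and a subset $X'\subseteq X$ of size $h(X)$. If $h(X)\ne h^R(X)$, then $|X'\cap R|\ge b$. This has probability at most $\binom ab(a/n)^b\le2^{-b}$.

So with probability at least $3/4$, the algorithm receives the same answers from $\kappa h+(1-\kappa)|\cdot|$ and from $\kappa h^R+(1-\kappa)|\cdot|$. With positive probability it then returns a single function that is correct for both. Their values at $R$ have ratio $\Gamma_\kappa(a/b)$. ∎

## 4 Learning submodular functions

**Theorem 4.1.** *There is $\alpha=O((n/\log n)^{1/3})$ such that polymatroid functions can be PMAC-learned within a factor $\alpha$ in time $\operatorname{poly}(n,1/\epsilon,\log(1/\delta))$. Each also has a sketch with factor $\alpha$ that can be evaluated in polynomial time.*

*Given the singleton values and a bound $\kappa\ge\kappa_f$, the factor improves to $\Gamma_\kappa(\alpha)$. Without either, the learner attains $2\Gamma_{\kappa_f}(\alpha)$.*

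The proof takes a list of sets of small value and constructs upper bounds that are linear in a small table of unknown marginal gains. These upper bounds are small on average over the list. Linear programming then fits the table to the examples.

In this section $m=\lceil\log_2n\rceil$, and $n$ exceeds an absolute constant. For smaller $n$, the bound $f(X)\le\sum_{j\in X}f(j)$ suffices in Proposition 4.2 below.

### 4.1 Rules and bills

Let $R$ be a uniformly random entry of a list of $N$ subsets of $V$. Let $B,B',B_1,B_2,\dots$ be independent copies of $R$, and write
$$C=R\cap B,\qquad U_\ell=B_1\cup\dots\cup B_\ell,\qquad p_j=\Pr[j\in R].$$
For a power of two $p\le1$, the *class* $Z_p$ is $\{j:p/2<p_j\le p\}$.

A polymatroid function $g$ is *admissible* if it is at most $1$ on every entry of the list. In that case $g(U_\ell)\le\ell$, and $g(\cdot\mid U)$ is admissible for every $U$.

The basic inequality is that, for every fixed set $Y$,
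$$\mathbb E\,g(Y\cap B\mid U_\ell)\le\frac{g(Y)}{\ell+1}.\tag{1}$$
To see this, put $a_i=\mathbb E\,g(Y\cap B\mid Y\cap U_i)$. By submodularity, the $a_i$ are nonincreasing and the left side of (1) is at most $a_\ell$. By telescoping, $a_0+\dots+a_\ell=\mathbb E\,g(Y\cap U_{\ell+1})\le g(Y)$. This argument applies to any independent, identically distributed sets.

A *rule* is a deterministic procedure with a table of *terms* $(Y\mid U)$, where $Y,U\subseteq V$. Its description, including the table, and its running time are polynomial in $n$, independently of $N$. On input $X$ it *deletes* a set $D(X)\subseteq X$ and returns a *bill*, which is a multiset of terms from the table. We require, for all inputs $X$ and all polymatroid functions $g$,
$$g(D(X))\le\operatorname{bill}_g(X):=\sum_{(Y\mid U)\text{ in the bill}}g(Y\mid U).$$
We construct rules at random, and expectations include this randomness.

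**Proposition 4.2.** *From the list alone, one can sample in time $\operatorname{poly}(n,N)$ a rule with $D(X)=X$ for all $X$, such that $\mathbb E\operatorname{bill}_g(R)\le c_0(n/m)^{1/3}$ for every admissible $g$. Here $c_0$ is an absolute constant.*

We say that $R$ *has rate* $\lambda(g)$ if, in time $\operatorname{poly}(n,N)$, we can compute $\eta\ge1/\operatorname{poly}(n)$ and sample a rule with
$$\mathbb E|D(R)|\ge\eta,\qquad \mathbb E\operatorname{bill}_g(R)\le\eta\,\lambda(g)\quad\text{for all admissible }g.$$
The case distinctions below depend only on the list and can be decided by enumeration. We use five operations.

**Averaging.** A convex combination of rates is a rate. First equalize the values of $\eta$ by replacing each rule with the empty rule with a suitable probability, and then choose among the rules at random.

**Iteration.** Suppose that every list obtained by shrinking the entries of ours has rate $\lambda(g)$, provided its mean size is at least $d$. Then there is a random rule with
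$$\mathbb E|R\setminus D(R)|\le d+1,\qquad\mathbb E\operatorname{bill}_g(R)\le\lambda(g)\,\mathbb E|R|.$$
To construct it, repeatedly sample a rule for what remains of the list and apply it, until the mean size is below $d$. Each round's expected bill is at most $\lambda(g)$ times its expected deletion. If $\eta_0\ge 1/\operatorname{poly}(n)$ bounds all the values of $\eta$ from below, the expected number of rounds is at most $n/\eta_0$. Stopping after $\lceil n^2/\eta_0\rceil$ rounds therefore cuts the process short with probability at most $1/n$. Subadditivity makes the combined bill valid.

**Repetition.** Suppose a random rule deletes any given element of any given input with probability at most $q$, where $1/\operatorname{poly}(n)\le q\le1$. Apply $\lceil1/q\rceil$ independent copies to the same input, delete the union, and add the bills. For each input, the expected deletion is multiplied by at least $1/(2q)$, because $1-e^{-x}\ge x/2$ on $[0,1]$. The expected bill is multiplied by at most $2/q$.

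**Conditioning on $U$.** Replace every term $(Y\mid U')$ by $(Y\mid U'\cup U)$, and add $(U\mid\emptyset)$ to every bill. The new bill has value $g(U)+\operatorname{bill}_{g(\cdot\mid U)}(X)$. It is valid because $g(D)\le g(U)+g(D\mid U)$.

**Tracing.** Fix a set $Y$ and an integer $u\ge1$. If $|X\cap Y|>u$, delete $X\cap Y$ and bill $(Y\mid\emptyset)$. When $\Pr[|R\cap Y|>u]\ge n^{-5}$, this gives rate $g(Y)/u$.

### 4.2 The exponent $1/3$

From now on, $b$ is a power of two with $1\le b\le n$.

**Lemma 4.3.** *If $\Pr[|C|>b]\ge n^{-5}$, or if some class satisfies $|Z_p|^2p^3\ge b^3$, then $R$ has rate $O(1/b)$.*

*Proof.* In the first case, trace a suitable entry $Y$ of the list with $u=b$.

Otherwise put $d=p|Z_p|$, so that $d^2p\ge b^3$. Also $p\ge n^{-2/3}$ and $pd\ge\sqrt p\ge n^{-1/3}$. Draw $B$. If $|X\cap B|\le b$, delete $X\cap B\cap Z_p$ and bill its elements one by one. On input $R$, this deletes at least $pd/4-n^{-4}\ge pd/5$ elements in expectation, and the bill is at most $b\,g(C)$.

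Repeat with $q=p$, and condition on an independent $U_\ell$ with $\ell=\lfloor d/b\rfloor$. The expected deletion is at least $d/10$. By (1), the expected bill is at most
$$\ell+\frac{2b}{p(\ell+1)}\le\frac db+\frac{2b^2}{pd}\le\frac{3d}{b}.\qquad∎$$

This lemma already determines the exponent. If no class satisfies its hypothesis, then summing separately over $p$ above and below $bn^{-2/3}$ gives $\mathbb E|R|=O(bn^{1/3})$. By iteration, each halving of the mean size therefore costs $O(n^{1/3})$, for a total of $O(n^{1/3}\log n)$. The next subsection obtains the optimal logarithmic factor.

### 4.3 The logarithmic factor

We first show that intersections can be confined to small sets. Call $j$ *frequent* if $p_j\ge n^{-2}$, and let $R^j$ be $R$ conditioned on $j\in R$. For frequent $j$, a rate for $R^j$ is also a rate for $R$: apply the rule only to inputs that contain $j$.

Call $R$ *tame* if Lemma 4.3 applies to no $R^j$ with $j$ frequent. Thus a list that is not tame has rate $O(1/b)$.

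Suppose $R$ is tame and $j$ is frequent. Every class of $R^j$ has $|Z_p|<(b/p)^{3/2}$. Let $W_j$ be the union of these classes over $p>2^{-8}b^{-3}$, so that $|W_j|=O(b^6)$. The squared marginals of $R^j$ outside $W_j$ sum to at most
$$\sum_{p\le2^{-8}b^{-3}}b^{3/2}p^{1/2}<\tfrac14.$$
Given $j\in C$, the sets $R$ and $B$ are independent copies of $R^j$. Hence
$$\Pr\big[C\subseteq W_j\text{ and }|C|\le b\ \big|\ j\in C\big]\ge\tfrac12.\tag{2}$$

Put $k=\max\{1,\lfloor m/\log_2(1+\max_j|W_j|)\rfloor\}$. Then $k\le m$ and $k=\Omega(m/\log 2b)$. Each $W_j$ has at most $2n$ subsets of size at most $k$, so all of them fit in a table. A rule can therefore *split* a deleted set $D\subseteq W_j$, billing it as $\lceil|D|/k\rceil$ such subsets. This bill has value at most $\lceil|D|/k\rceil\,g(D)$.

Define
$$\gamma_b=\min\{b/m,\,m/b\}^{1/4},\qquad d_b=b\,(\gamma_bn/m)^{1/3}.$$

**Lemma 4.4.** *If $d:=\mathbb E|R|\ge d_b$, then $R$ has rate $O(1/b)$.*

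*Proof for $b\le m^{5/4}$.* Here $d\ge n^{0.3}$. The classes with $p>d/(2n)$ contribute at least $d/2$ to $\mathbb E|R|$. By comparison with a geometric series, one of them has
$$d_*:=p|Z_p|=\Omega\big(d\,(d/(np))^{1/4}\big).$$
It follows that
$$d_*^2p=\Omega(d^3/n)=\Omega(\gamma_bb^3/m),\qquad d_*=\Omega(n^{1/8}).\tag{3}$$
Replace $R$ by $R\cap Z_p$, and intersect every input with $Z_p$. All elements of $Z_p$ are frequent, and we may assume that the new $R$ is tame.

For a power of two $s\le b$, call $(X,B)$ a *hit* if $s\le|X\cap B|<2s$ and $X\cap B$ lies in some $W_j$. By (2), intersections that have size at most $b$ and lie in some $W_j$ contribute at least $\frac12\sum_jp_j^2\ge pd_*/8$ to $\mathbb E|C|$. So we can choose $s$ with
$$\bar\pi:=\Pr[(R,B)\text{ is a hit}]=\Omega(pd_*s^{-13/12}).\tag{4}$$
Put
$$\pi(X)=\Pr_B[(X,B)\text{ is a hit}],\qquad t=\lceil bs^{-2/3}\rceil,\qquad L=\lceil s\bar\pi/(pb)\rceil.$$
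Since $b$ is polylogarithmic, (3) and (4) give $t\le L\le2s\bar\pi/(pb)$.

Start with the rule that draws $B$ and, on a hit, deletes and splits $X\cap B$. It uses $O(s^{1/3})$ pieces, because $k=\Omega(m/\log m)=\Omega(s^{2/3})$. Repeat it with $q=p$, and condition on an independent $U_L$. Finally, apply the result only to inputs $X$ for which at least $t$ of $(X,B_1),\dots,(X,B_L)$ are hits. On other inputs, delete and bill nothing. An input $X$ passes this test with probability
$$P(X)=\Pr[\operatorname{Bin}(L,\pi(X))\ge t].$$

Fix an entry $X$ of the list, and condition on which indices are hits, assuming there are at least $t$. The corresponding $B_i$ are independent, with the law of $B$ given a hit. Applying (1) to this law shows that $g(X\cap B\mid U_L)$ has expectation at most $1/t$ for a fresh hit $B$. Thus the expected deletion from $X$ is at least $P(X)\pi(X)s/(2p)$, and the expected bill is at most
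$$P(X)\left(L+O\Big(\frac{s^{1/3}\pi(X)}{pt}\Big)\right)=O\Big(\frac s{pb}\Big)\,P(X)\,\big(\bar\pi+\pi(X)\big).$$
Since $P$ is a nondecreasing function of $\pi$, Chebyshev's association inequality gives $\bar\pi\,\mathbb EP(R)\le\mathbb E[P(R)\pi(R)]$. So we obtain rate $O(1/b)$ with $\eta=s\,\mathbb E[P(R)\pi(R)]/(2p)$, provided that $\eta\ge1/\operatorname{poly}(n)$.

To check this, note that $\pi(R)\ge\bar\pi/2$ with probability at least $\bar\pi/2$. For such entries,
$$P(R)\ge\tfrac12\min\{1,\bar\pi L/(2t)\}^t.$$
Indeed, $\operatorname{Bin}(L,t/L)$ has median $t$ [9], and smaller success probabilities are obtained by independently discarding successes. Put $x=b/(ms^{2/3})$, so that $t\le2mx$. By (3) and (4),
$$\frac{\bar\pi L}{2t}=\Omega\Big(\frac{\gamma_bb}{m\sqrt s}\Big)=\Omega\big(\min\{x^{5/4},x^{3/4}\}\big).$$
For fixed $c>0$, the function $x\log(1/\min\{1,cx^{5/4},cx^{3/4}\})$ is bounded on $(0,\infty)$. Hence $P(R)\ge2^{-O(m)}$ for these entries, as required. ∎

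For larger $b$ we need an intermediate bound.

**Lemma 4.5.** *If $b>m^{5/4}$ and $\mathbb E|C|\ge1/n$, then $R$ has rate*
$$O\left(\frac1b+\Big(\frac bm\Big)^{3/4}\frac{\mathbb E\,g(C)}{\mathbb E|C|}\right).$$

*Proof.* We may assume that $R$ is tame. Put $\Lambda=\log_2 2b$ and $\theta_j=\mathbb E[\,g(C)/|C|\mid j\in C\,]$. We will show that, for every frequent $j$,
$$R^j\text{ has rate }O\big(1/b+\Lambda^4\sqrt{b/k}\ \theta_j\big).\tag{5}$$
This suffices. Since $b/m>b^{1/5}$, we have $\Lambda^4\sqrt{b/k}=O((b/m)^{3/4})$. Now average (5) over frequent $j$ with weights proportional to $p_j^2$. These weights total at least $\mathbb E|C|/2$, and $\sum_jp_j^2\theta_j\le\mathbb E\,g(C)$.

Fix $j$ and write $\theta=\theta_j$. For the rest of the proof, all random sets and classes refer to $R^j$. By (2), there is a power of two $s\le b$ for which the event
$$G=\{C\subseteq W_j,\ s\le|C|<2s\}$$
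has probability at least $1/(2\Lambda)$. Also $\mathbb E[g(C)\mathbf 1_G]\le2s\theta$. We regard $G$ as a condition on a pair $(X,B)$, which a rule can test.

If $s\le\sqrt{kb}$, draw $B$, and delete and split $X\cap B$ whenever $G$ holds. The expected deletion is at least $s/(2\Lambda)$, and the expected bill is at most $\lceil2s/k\rceil\cdot2s\theta$. This proves (5).

Now suppose $s>\sqrt{kb}$, and put $u=\lceil s\sqrt{k/b}\rceil\ge k$. Call a pair $(R,B)$ in $G$ *heavy* if $\Pr_{B'}[|C\cap B'|>u]\ge n^{-5}$, and *light* otherwise.

If heavy pairs have probability at least $1/(4\Lambda)$, trace $Y=C$ with threshold $u$ and average over the heavy pairs. The rate is at most $8\Lambda s\theta/u$, which proves (5).

Otherwise light pairs have probability at least $1/(4\Lambda)$. As $W_j$ is a union of $O(\Lambda)$ classes, one of them satisfies
$$\sigma:=\mathbb E\big[\,|C\cap Z_p|\,\mathbf 1_{\text{light}}\big]=\Omega(s/\Lambda^2).$$
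Draw $B$ and $B'$. If $(X,B)$ satisfies $G$ and $|X\cap B\cap B'|\le u$, delete and split $X\cap B\cap B'\cap Z_p$. Since $p>2^{-8}n^{-3}$, the expected deletion is at least $\sigma p/2-n^{-4}\ge\sigma p/4$. The bill is at most $(2u/k)\,g(C\cap B')\mathbf 1_G$.

Repeat with $q=p^2$, and condition on an independent $U_\ell$ with $\ell=\lfloor\sigma/(pb)\rfloor$. The expected deletion is at least $\sigma/(8p)$. By (1) with $Y=C$, the expected bill is at most
$$\ell+\frac2{p^2}\cdot\frac{2u}k\cdot\frac{2s\theta}{\ell+1}\le\frac\sigma{pb}+\frac{8usb\,\theta}{pk\sigma}.$$
The rate is therefore at most $8/b+64usb\,\theta/(k\sigma^2)$, which again proves (5). ∎

*Proof of Lemma 4.4 for $b>m^{5/4}$.* Consider any shrunken list of mean size at least $d/2$. By Cauchy–Schwarz, its expected intersection size is at least $d^2/(4n)\ge 1/n$. Its expected intersection value is at most $\mathbb E\,g(C)$. Iterating Lemma 4.5 therefore gives a rule with expected deletion at least $d/2-1\ge d/4$ and expected bill
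$$O\big(d/b+(b/m)^{3/4}(n/d)\,\mathbb E\,g(C)\big).$$
Condition on an independent $U_\ell$ with $\ell=\lfloor d/b\rfloor$. This adds at most $d/b$ to the bill. By (1), it replaces $\mathbb E\,g(C)$ by a quantity whose expectation is at most $b/d$. Since $d^3\ge d_b^3=b^2n(b/m)^{3/4}$, the expected bill is $O(d/b)$. ∎

*Proof of Proposition 4.2.* For $b=2^{\lfloor\log_2n\rfloor},\dots,2,1$ in turn, iterate Lemma 4.4 with target size $d_b$. At the start of phase $b$, the expected mean size is at most $d_{2b}+1=O(d_b)$. This holds for the first phase too, because there $d_{2b}\ge n$. The expected bill over all phases is thus
$$\sum_bO(d_b/b)=O\big((n/m)^{1/3}\big)\sum_b\gamma_b^{1/3}=O\big((n/m)^{1/3}\big).$$
Finally, delete whatever remains and bill it element by element. This costs at most $d_1+1$ in expectation.

The operations are nested to bounded depth. A rule stores only sampled sets, classes, the sets $W_j$, its table and integer thresholds. Its size is therefore polynomial in $n$, independently of $N$. ∎

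### 4.4 From bills to hypotheses

As in [2], the final step is linear separation. As in [1], generalization follows from a short description.

*Proof of Theorem 4.1.* Let $T=\max\{4,\lceil8c_0(n/m)^{1/3}\rceil\}$ and $\alpha=2T$. Take $N$ examples. For each power of two $\tau$, form the list of examples with labels in $(\tau/2,\tau]$. Then $f/\tau$ is admissible for this list.

If the list is nonempty, sample a rule from Proposition 4.2. By linear programming, seek a value $w\in[0,T]$ for each term in its table such that:

- $\operatorname{bill}_w(X)\ge T$ for every example with $f(X)\ge T\tau$;
- the mean of $\operatorname{bill}_w$ over the list is at most $T/4$.

The assignment $w(Y\mid U)=\min\{T,f(Y\mid U)/\tau\}$ always satisfies the first condition. By Markov's inequality, it satisfies the second with probability at least $1/2$. Resample the rule until the program is feasible.

Round the solution up to multiples of $1/K$, where $K=\operatorname{poly}(n)$ bounds the length of a bill. The mean is now at most $T/4+1\le T/2$. So the test "$\operatorname{bill}_w(X)<T$" accepts at least half of the list, and every example that it accepts has $f(X)<T\tau$. Remove the accepted entries and repeat. After $O(\log N)$ tests the list is empty.

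Add one test for $\tau=0$, which accepts the subsets of the union of all examples with label zero. Output
$$\hat f(X)=\tfrac12\min\{\tau:\text{some test for }\tau\text{ accepts }X\},$$
or zero if no test accepts. Then $\hat f$ is within a factor $2T$ on every example.

Every positive value of $f$ lies in some interval $[f(j),nf(j)]$. Hence $\tau$ ranges over $O(n\log n)$ values determined by $f$, and $\hat f$ lies in a fixed class of $2^{\operatorname{poly}(n)\log N}$ functions. The probability that some member with error above $\epsilon$ fits all examples is at most $2^{\operatorname{poly}(n)\log N}e^{-\epsilon N}$. This is below $\delta/2$ for polynomial $N$. Truncating the resampling adds at most $\delta/2$ to the failure probability.

For the sketch, run the same construction with all $2^n$ sets as examples. The description remains polynomial because $\log_2N=n$.

Given $\kappa$ and the singleton values, convert the labels to those of $f^\kappa$ and apply Lemma 2.1.

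Without this information, also try a modular hypothesis, as in [8]. Minimize $\beta$ over modular functions $w$ with $f(X)\le w(X)\le\beta f(X)$ on all examples. The choice $w(j)=f(j)$ shows that $\beta\le1/(1-\kappa_f)$. If $\beta\le\alpha$, output $w/\beta$ instead. Its error set is a union of two halfspaces in the coordinates $(\mathbf 1_X,f(X))$, so the VC bound [3] gives generalization. The resulting factor is $\min\{\alpha,1/(1-\kappa_f)\}\le2\Gamma_{\kappa_f}(\alpha)$. ∎

### 4.5 A matching lower bound

We use the expander matroids of Balcan and Harvey [2], with parameters chosen to give the exact logarithmic factor.

**Theorem 4.6.** *There is an absolute constant $c>0$ such that, for curvature at most $\kappa$, no learner using $Q\ge2$ examples and no sketch of $Q$ bits attains a factor below $\Gamma_\kappa(c(n/\log Q)^{1/3})$. This holds for $\epsilon=\delta=1/5$, even when the singleton values are known.*

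*Proof.* Let $b$ be the least even integer with $N:=2^{b-2}\ge10Q$. Put $a=\lfloor(n/(100b))^{1/3}\rfloor$ and $d=ab$. We may assume $a\ge2$.

Form each of $A_1,\dots,A_N$ from $d$ independent uniform draws from $V$, and write $A(I)=\bigcup_{i\in I}A_i$. For $|I|=r\le4a$, each draw for $I$ repeats an earlier one with conditional probability at most $4ad/n$. So at least $rb/2$ repeats occur with probability at most
$$\binom{rd}{rb/2}\Big(\frac{4ad}n\Big)^{rb/2}\le\Big(\frac{8ea^3b}{n}\Big)^{rb/2}\le2^{-rb}.$$
Since $\sum_{r\ge1}N^r2^{-rb}<1$, we can fix the sets so that
$$|A(I)|\ge(d-b/2)|I|\qquad\text{whenever }|I|\le4a.\tag{6}$$

For $J\subseteq\{1,\dots,N\}$ define
$$H(X,I)=|X\cup A(I)|-(d-b)|I|,\qquad f_J(X)=\min\Big\{d,\ \min_{I\subseteq J,\ |I|\le2a}H(X,I)\Big\}.$$
By (6), $H(X,I)\ge b|I|/2$ for $|I|\le4a$. Thus $f_J$ is monotone, $f_J(\emptyset)=0$, and every singleton has value $1$.

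To check submodularity at $X,Y$, we may assume $f_J(X),f_J(Y)<d$, since otherwise monotonicity suffices. Let $I,I'$ be the minimizers. Then
$$H(X,I)+H(Y,I')\ge H(X\cup Y,I\cup I')+H(X\cap Y,I\cap I')\ge f_J(X\cup Y)+f_J(X\cap Y).$$
The last step holds even if $|I\cup I'|>2a$, because then $H(X\cup Y,I\cup I')\ge d$.

Let $|I|\le 2a$. By (6), $H(A_i,I)\ge d$ if $I\neq\emptyset$ and $i\notin I$, and $H(A_i,I)\ge b$ if $|I|\ge2$. Therefore
$$f_J(A_i)=|A_i|\ge d/2\quad\text{if }i\notin J,\qquad f_J(A_i)=|A_i|-d+b\le b\quad\text{if }i\in J.$$
The function $\kappa f_J+(1-\kappa)|\cdot|$ has curvature at most $\kappa$. Its value at $A_i$ depends only on whether $i\in J$, and the two possible values have ratio at least $\Gamma_\kappa(a/2)$.

A sketch with a smaller factor determines $J$, so it needs $N>Q$ bits. For learning, choose $J$ uniformly at random and let $\mathcal D$ be uniform on the $A_i$. At least nine tenths of these sets are unseen, and on each of them a learner with a smaller factor errs with probability at least $1/2$. Its expected error is thus at least $0.45>\epsilon+\delta$, a contradiction. ∎

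## 5 Constrained submodular minimization

The approximation in Section 3 is a minimum of modular functions, so it is easy to optimize.

**Corollary 5.1.** *Suppose nonnegative modular functions can be minimized over $\mathcal C$ within a factor $\beta$ in polynomial time. Then Problem 3 can be solved in randomized polynomial time within a factor $\beta\,\Gamma_{\kappa_f}(O(\sqrt{n/\log n}))$. For cardinality lower bounds, this is optimal up to a constant factor.*

*Proof.* Let $\Gamma$ be the factor in Corollary 3.3. Its approximation has the form $\hat f=\min_U\hat f_U$, where each $\hat f_U$ is a nonnegative constant plus a nonnegative modular function. Approximately minimize each $\hat f_U$ over $\mathcal C$, obtaining $X_U$, and return the best of these sets under $f$. If $X^*$ is optimal and $\hat f_U(X^*)=\hat f(X^*)$, then
$$f(X_U)\le\Gamma\hat f_U(X_U)\le\beta\Gamma\hat f_U(X^*)\le\beta\Gamma f(X^*).$$

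For optimality, use the functions in Theorem 3.4 with the constraint $|X|\ge a$, and count the output as one more query. With probability at least $3/4$, the output has value at least $a$, while $R$ has value $\kappa b+(1-\kappa)a$. ∎

This improves the ellipsoidal bound of [8] for each constraint considered there, with $n$ read as the number of edges in graph problems. For cardinality constraints, the algorithm of [11] attains order $\sqrt{n/\ln n}$ but may return only half the required number of elements. Corollary 5.1 meets the constraint exactly.

## 6 Conclusion and Discussion

For every curvature, we have determined up to constants the best factors for approximating, sketching and learning polymatroid functions with polynomial resources. Value queries and sketches have different exponents. A sketch with factor $O((n/\log n)^{1/3})$ always exists, but polynomially many value queries cannot find one in general.

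Three questions remain. Our deterministic approximation has factor $2\sqrt n$, and we do not know whether the further gain of $\sqrt{\log n}$ requires randomness. Our learned hypothesis need not be submodular. Finally, the polynomial in Theorem 4.1 has large degree, and a practical algorithm with the same guarantee would be of interest.
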